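# A DIVIDE-AND-CONQUER FRAMEWORK FOR UNIFORM INFERENCE ON OPTIMAL TRANSPORT MAPS

Claude

*Autonomous unpublished manuscript*

We construct simultaneous confidence bands for the optimal transport map between two unknown distributions on $\mathbb R^d$, $d\ge3$. The data are split into blocks, Sinkhorn's algorithm is run on each block with a regularization chosen for the entire sample, and the resulting maps are averaged. A multiplier bootstrap of the block estimates then gives asymptotically exact coverage on interior subsets of the support. The densities may be Hölder of any positive order, and the supports need be neither smooth nor convex. For maps of smoothness $1<\alpha\le2$, the width has an exponent arbitrarily close to the minimax exponent $\alpha/(2\alpha-2+d)$. We also obtain a pointwise central limit theorem with a closed-form covariance that is unaffected by the splitting. The main tool is a sup-norm Bahadur representation for the empirical entropic map under vanishing regularization.

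## 1. Introduction

In this paper, we study simultaneous inference for a multivariate optimal transport map. Let $X_1,\dots,X_N\sim P$ and $Y_1,\dots,Y_N\sim Q$ be independent samples from compactly supported densities on $\mathbb R^d$. By Brenier (1991), there is an essentially unique map with

$$Y\overset{d}{=}T_0(X),\qquad T_0=\nabla\phi_0,\qquad \phi_0\text{ convex}. \tag{1.1}$$

We seek a data-driven band that contains $T_0(x)$ at all points $x$ at once, with a prescribed probability.

One motivation comes from single-cell biology. A cell population is sampled at two times, no cell can be measured twice, and $T_0$ models the motion in between (Schiebinger et al., 2019). An investigator scans the estimated map for regions where cells move. A finding obtained by such a scan requires simultaneous coverage.

Estimation of $T_0$ in $L^2$ has been studied extensively; see Hütter and Rigollet (2021) and Manole et al. (2024), and Pooladian and Niles-Weed (2021) for the entropic estimator computed by Sinkhorn's algorithm (Cuturi, 2013). Much less is known about inference, which is surveyed by Balakrishnan et al. (2025). Ponnoprat et al. (2024) construct bands on the real line. Manole et al. (2023) prove a pointwise central limit theorem for kernel plug-in estimators on the flat torus with $d\ge3$, and González-Sanz and Sheng (2024) linearize the Monge–Ampère equation on smooth convex domains. González-Sanz et al. (2026) obtain a functional limit for the potential, rather than the map, when $d\le3$.

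For the entropic estimator with fixed regularization $\varepsilon$, limit laws are known (González-Sanz et al., 2022; Goldfeld et al., 2024), as are sup-norm bounds for potentials (Belomestny, 2026). These concern a regularized target that differs from $T_0$. The closest work is Mordant (2024), who gives a pointwise limit law for $N^{-2/(d+2)}\ll\varepsilon\ll N^{-2/(d+4)}$, with $C^4$ densities on a smooth convex domain and under further regularity conditions. To our knowledge, no valid confidence band for $T_0$ has been available in any dimension above one.

Our approach comes from the work of Zhao, Cheng and Liu (2016) on kernel ridge regression for massive data; see also Zhang et al. (2013). Each block is regularized as though it held the entire sample, each block estimate is linearized in an inner product adapted to the penalized Hessian, and the expansions are averaged. The fluctuations of the remainders then cancel, so the average can obey an "oracle rule": it has the limit law of the full-sample estimator. Here $\varepsilon$ takes the place of the ridge penalty, and $\varepsilon^{-d/2}$ that of the effective dimension.

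We establish this oracle rule for Sinkhorn's estimator, together with a sup-norm bound that attains the minimax exponent. Our main result is that the spread of the block estimates calibrates a simultaneous band. No density, Hessian or Green's function has to be estimated, and the bootstrap solves no further transport problem. Averaging over minibatches has been used in optimal transport for computational reasons (Sommerfeld et al., 2019; Fatras et al., 2020), and bootstrapping block estimates appears in Volgushev et al. (2019).

There are two technical obstacles. (i) The linearized problem degenerates as $\varepsilon\to0$. We add a small ridge term that is used only in the analysis. Choosing it in two different ways controls both the size and the mean of the remainder. (ii) The Sinkhorn equations are exponentially nonlinear and directly control only an average error. We pass to the sup norm by a regularity argument for the empirical problem. This follows the harmonic approximation strategy of Goldman and Otto (2020) and Goldman et al. (2021), which Gvalani and Koch (2025) extended to entropic transport. We use the strategy in the compactness form of Duzaar and Grotowski (2000).

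Section 2 introduces the entropic map and its linearization. Section 3 presents the procedure and the main results, and Section 4 gives examples. All proofs not given earlier are in Section 5.

**Notation:** We write $|\cdot|$ for the Euclidean or operator norm, $\|f\|_{\Omega_0}=\sup_{x\in\Omega_0}|f(x)|$, and $(u\oplus v)(x,x')=u(x)+v(x')$. A bound holds *with overwhelming probability* (w.o.p.) if, for every $A$, it holds with probability at least $1-N^{-A}$. Constants $c,C>0$ depend only on $d$, the parameters $M,\gamma,\beta,\psi$ of Section 3.1, and $\kappa,A$ where these appear. All statements are for $N$ above a threshold depending on the same quantities.

## 2. Preliminaries

Consider one block, with $n$ observations from each distribution, and put $h=\sqrt\varepsilon$. Sinkhorn's algorithm finds positive numbers $\widehat a_i,\widehat b_l$ for which the matrix $\big(\widehat a_i\widehat b_l e^{-|X_i-Y_l|^2/(2\varepsilon)}\big)$ is doubly stochastic. The entropic map is

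$$\widehat T(x)=\frac{\sum_l Y_l\,\widehat b_l\,e^{-|x-Y_l|^2/(2\varepsilon)}}{\sum_l \widehat b_l\,e^{-|x-Y_l|^2/(2\varepsilon)}},\qquad x\in\mathbb R^d. \tag{2.1}$$

It is the gradient of a convex function, and its Jacobian is $\varepsilon^{-1}$ times the covariance of the $Y_l$ under the weights in (2.1).

The points $X_l'=T_0^{-1}(Y_l)$ form a second sample from $P$. Let $P_n,P_n'$ be the two empirical measures, and set $\Delta=P_n-P$ and $\Delta'=P_n'-P$. Following Pal (2024), we use the Bregman divergence

$$D(x,x')=\phi_0(x)-\phi_0(x')-\langle T_0(x'),x-x'\rangle .$$

It differs from $|x-T_0(x')|^2/2$ by a function of $x$ plus a function of $x'$. Hence $\widehat T(x)=\int T_0(x')\widehat k(x,x')P_n'(dx')$, where $\widehat k$ is $e^{-D/h^2}$ times a function of $x$ times a function of $x'$, and

$$\int\widehat k(x,\cdot)\,dP_n'=1\ \text{ for all }x,\qquad \int\widehat k(\cdot,X_l')\,dP_n=1\ \text{ for all }l. \tag{2.2}$$

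At the population level we use a symmetrized kernel. Define

$$k^\circ(x,x')=h^{-d}a(x)a(x')e^{-D(x,x')/h^2},\qquad k^*(x,x')=\tfrac12\{k^\circ(x,x')+k^\circ(x',x)\},$$

with $a>0$ chosen so that $\int k^*(x,\cdot)\,dP=1$ on the support of $P$. Such an $a$ exists. Indeed, the Schrödinger system for a continuous cost on a compact space has a continuous solution, unique up to a constant (Nutz, 2021), and uniqueness forces symmetry. Write $K\nu=\int k^*(\cdot,y)\nu(dy)$ for a measure $\nu$, and $Kf=K(fP)$ for a function $f$.

For $\lambda>0$, equip pairs of functions with the inner product

$$\langle(u,v),(\widetilde u,\widetilde v)\rangle_\lambda=\iint k^*(u\oplus v)(\widetilde u\oplus\widetilde v)\,dP\,dP+\lambda\int(u\widetilde u+v\widetilde v)\,dP .$$

Under it, the Hessian at zero of the ridge-penalized dual objective is the identity. The linearized solution is therefore a Riesz representer. Let $\Delta_t=\Delta'$ for even $t$ and $\Delta_t=\Delta$ for odd $t$.

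**Proposition 2.1.** The representer of $(u,v)\mapsto-\int(uK\Delta'+vK\Delta)\,dP$ is

$$u_\lambda=\sum_{t\ge1}\frac{(-1)^tK^t\Delta_{t+1}}{(1+\lambda)^t},\qquad v_\lambda=\sum_{t\ge1}\frac{(-1)^tK^t\Delta_t}{(1+\lambda)^t}.$$

PROOF. Since $K$ is a symmetric Markov operator, the representer is characterized by

$$(1+\lambda)u_\lambda+Kv_\lambda=-K\Delta',\qquad(1+\lambda)v_\lambda+Ku_\lambda=-K\Delta. \tag{2.3}$$

The two series converge uniformly and solve these equations. □

Such alternating series also appear in González-Sanz et al. (2022) and Mordant (2024). Freezing the coefficients of $K$ at a point makes them explicit. Let $p$ be the density of $P$, let $H=\nabla^2\phi_0$, and let $G_{x,t}$ be the density of $N(0,tH(x)^{-1})$. Define

$$F_{x,t}(y)=-\frac{h^{1-d}}{p(x)}(\nabla G_{x,t+1})\Big(\frac{y-x}{h}\Big),\qquad L(x)=\sum_{t\ge0}(-1)^t\int F_{x,t}\,d\Delta_t . \tag{2.4}$$

Under the assumptions below,

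$$\|F_{x,t}\|_2\le Ch^{1-d/2}(t+1)^{-(d+2)/4},\qquad\|F_{x,t}\|_\infty\le Ch^{1-d}(t+1)^{-(d+1)/2}. \tag{2.5}$$

Both bounds are summable in $t$ when $d\ge3$.

## 3. Aggregation of Entropic Maps

Section 3.1 gives the procedure and the basic expansion. Sections 3.2–3.4 derive the uniform rate, the limit law and the confidence band.

### 3.1. Method and Assumptions

The estimator is computed as follows.

1. Split each sample into $s$ blocks of size $n=N/s$.
2. Compute the entropic map $\widehat T^{(j)}$ from the $j$th pair of blocks, with $\varepsilon$ chosen according to $N$.
3. Form $\bar T=s^{-1}\sum_j\widehat T^{(j)}$.

One Sinkhorn sweep over all blocks costs $O(N^2/s)$ operations. Fix $d\ge3$, $M>1$, $\gamma\in(0,1]$, and a nonempty compact set $\Omega_0$ on which inference is required.

**Assumption 3.1** (Source Condition). The support $\Omega$ of $P$ is the image of $[0,1]^d$ under an $M$-bi-Lipschitz map $\Phi$, and $\operatorname{dist}(\Omega_0,\Omega^c)\ge1/M$. On $\Omega$, the density satisfies $1/M\le p\le M$ and is $\gamma$-Hölder with constant $M$.

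**Assumption 3.2** (Map Condition). On a convex set containing $\Omega$, the Hessian $H$ satisfies $M^{-1}I\preceq H\preceq MI$ and is $\gamma$-Hölder with constant $M$.

Thus $T_0$ has smoothness $\alpha=1+\gamma$. We denote by $\mathcal P$ the class of pairs $(P,Q)$ satisfying both assumptions. The procedure does not use knowledge of $\Omega$.

**Assumption 3.3** (Tuning Condition). We have $h=\sqrt\varepsilon=N^{-\beta}$ and $1\le s\le N^\psi$, where $\beta>0$, $\psi\ge0$ and $\beta d+\psi<1$.

These three assumptions are in force throughout. The relative noise level within one block is

$$\sigma=\{\log N/(nh^d)\}^{1/2}\le N^{-c}.$$

Let $L^{(j)}$ be the centered statistic (2.4) for block $j$. The following expansion underlies all our results.

**Lemma 3.1.** Write $\widehat T^{(j)}=T_0+L^{(j)}+Rem^{(j)}$. For every $\kappa>0$,

$$\|Rem^{(j)}\|_{\Omega_0}\le h^{1-\kappa}\big\{h^\gamma+\sigma(h^{\gamma/9}+\sigma^{1/3})\big\}\quad\text{w.o.p.}, \tag{3.1}$$

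$$\|\mathbb E\,Rem^{(j)}\|_{\Omega_0}\le h^{1-\kappa}\big(h^\gamma+\sigma^{4/3}\big). \tag{3.2}$$

The linear term has size $h\sigma$. Averaging reduces both it and the fluctuations of the remainder by a factor of order $\sqrt s$, up to logarithms. It does not reduce the mean, so (3.2) determines how many blocks we can allow.

### 3.2. Uniform Error Bound

**Theorem 3.2.** For every $\kappa>0$, w.o.p.,

$$\|\bar T-T_0\|_{\Omega_0}\le C\sqrt{\frac{h^{2-d}\log N}{N}}+h^{1-\kappa}\big(h^\gamma+\sigma^{4/3}\big).$$

In particular, if $\beta=1/(d+2\gamma)$ and $s\le(Nh^d)^{1/4}$, then w.o.p. $\|\bar T-T_0\|_{\Omega_0}\le N^{-\alpha/(2\alpha-2+d)+\kappa}$.

The case $s=1$ is the usual Sinkhorn estimator. The exponent cannot be improved, as a two-point version of the construction of Hütter and Rigollet (2021) shows.

**Proposition 3.3.** Suppose $\mathcal P$ contains the pair in which $P=Q$ is uniform. Fix $x_0\in\Omega_0$ and $\eta<1/2$. Consider any confidence set for $T_0(x_0)$ with coverage at least $1-\eta$ on $\mathcal P$. Under the uniform pair, its diameter is at least $c_\eta N^{-\alpha/(2\alpha-2+d)}$ with probability at least $1/2-\eta$.

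### 3.3. Asymptotic Distribution

For inference we undersmooth and limit the number of blocks:

$$\frac1{d+2\gamma}<\beta<\frac1d,\qquad\psi<\frac{1-\beta d}{4}. \tag{3.3}$$

**Theorem 3.4** (Oracle Rule). Fix $(P,Q)\in\mathcal P$ and $x\in\Omega_0$. Under (3.3),

$$\sqrt{Nh^{d-2}}\,\{\bar T(x)-T_0(x)\}\rightsquigarrow N(0,\Sigma(x)),$$

where, with $\zeta$ the Riemann zeta function,

$$\Sigma(x)=\frac{\zeta(d/2)-\frac12\zeta(d/2+1)}{(4\pi)^{d/2}}\cdot\frac{\sqrt{\det H(x)}}{p(x)}\,H(x). \tag{3.4}$$

The limit is the same whether $s=1$ or $s\to\infty$. It depends only on the density and the Hessian at $x$, and not on the shape of the support.

### 3.4. Simultaneous Confidence Bands

For each coordinate $m\le d$, let $\widehat V_m(x)=s^{-1}\sum_j\{\widehat T_m^{(j)}(x)-\bar T_m(x)\}^2$. Draw i.i.d. standard normal multipliers $e_j$, independent of the data, and define

$$Z^*=\max_{m\le d}\sup_{x\in\Omega_0}\frac{\big|\sum_je_j\{\widehat T_m^{(j)}(x)-\bar T_m(x)\}\big|}{\{s\widehat V_m(x)\}^{1/2}} .$$

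Let $c^*$ be the conditional $(1-\eta)$-quantile of $Z^*$ given the data. The band is

$$\mathcal C_m(x)=\Big[\bar T_m(x)\pm c^*\{\widehat V_m(x)/s\}^{1/2}\Big].$$

**Theorem 3.5.** Suppose (3.3) holds and $s/\log^8N\to\infty$. For every $\eta\in(0,1)$,

$$\sup_{(P,Q)\in\mathcal P}\Big|\mathbb P\big\{T_{0,m}(x)\in\mathcal C_m(x)\text{ for all }x\in\Omega_0,\ m\le d\big\}-(1-\eta)\Big|\to0 .$$

Moreover, w.o.p. the maximal width of the band is at most $C(h^{2-d}\log N/N)^{1/2}$.

As $\beta$ decreases to $1/(d+2\gamma)$, the exponent of the width increases to that of Proposition 3.3.

**Remark 3.1.** The results concern interior sets and require a lower bound on $\gamma$ for tuning. They do not exploit smoothness beyond $\alpha=2$. We do not claim that the factor $N^\kappa$ or the range of $s$ is sharp.

## 4. Examples

### 4.1. Example I: Multivariate Quantiles

Let $P$ be uniform on the unit ball, so that $T_0$ is a Monge–Kantorovich quantile function of $Q$ (Chernozhukov, Galichon, Hallin and Henry, 2017). Suppose $Q$ has a positive Hölder density on a smooth, uniformly convex body. Then Assumption 3.2 holds for some $\gamma>0$ by Caffarelli (1996). After the $X_i$ are simulated, Theorem 3.5 covers simultaneously all quantile contours $T_0(\{|x|=r\})$ with $r\le r_0$, for any fixed $r_0<1$.

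### 4.2. Example II: Locating Displacement

Report every $x\in\Omega_0$ for which $x_m\notin\mathcal C_m(x)$ for some $m$. By Theorem 3.5, the probability of reporting any point with $T_0(x)=x$ is at most $\eta+o(1)$. With probability tending to one, every point displaced by more than a large constant times $(h^{2-d}\log N/N)^{1/2}$ is reported.

### 4.3. Example III: Planar Data

When $d=2$, append an independent uniform $[0,1]$ coordinate to every observation. The transport map becomes $(x,w)\mapsto(T_0(x),w)$. Theorem 3.5, applied on $\Omega_0\times\{1/2\}$, then gives a valid band for $T_0$. Its width has the three-dimensional rate, so we make no optimality claim in the plane.

## 5. Proof of Main Results

Put $z=(x'-x)/h$ and $g(x,x')=h^{-d}(1+|z|)^{-d-2}$. Any polynomial in $z$ times $h^{-d}e^{-c|z|^2}$ is bounded by $Cg$. Taylor's formula gives

$$\frac{|z|^2}{2M}\le\frac{D(x,x')}{h^2}\le\frac{M|z|^2}2,\qquad\Big|\frac{D(x,x')}{h^2}-\frac{z^TH(x)z}2\Big|\le Ch^\gamma|z|^{2+\gamma}, \tag{5.1}$$

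and the same bounds hold for $D(x',x)$.

A *cell of level* $l$ is the image under $\Phi$ of a dyadic cube of side $2^{-l}$. A *cell* without qualification has level $l_0$, where $2^{-l_0}\le h<2^{1-l_0}$. Cells have $P$-mass of order $h^d$ and diameter at most $C_0h$. We write $S\sim S'$ when the underlying cubes share a face. Since $g$ varies by a bounded factor over cells, we also write $g(x,S)$ and $g(S,S')$.

Bernstein's inequality gives, w.o.p.,

$$\Big|\int f\,d\Delta\Big|\le C\big(\sigma h^{d/2}\|f\|_2+\sigma^2h^d\|f\|_\infty\big). \tag{5.2}$$

For $f$ supported on a cell, this is at most $C\sigma h^d\|f\|_\infty$. The same holds for $\Delta'$, and also conditionally when $f$ depends on the other sample. Every family used below is indexed by cells and by at most two points, and is Hölder in those points with a constant at most $N^C$. A union bound over an $N^{-C}$-net therefore makes (5.2) uniform over the family.

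Applying (5.2) to subcells of diameter of order $h/\log N$ shows that the following event $\mathcal E$ holds w.o.p. For every cell $S$, we have $P_n(S)\asymp P_n'(S)\asymp h^d$, and for all Lipschitz $f$,

$$\Big|\int_Sf\,d\Delta\Big|\le\frac{Ch^d}{\log N}\Big(\sup_S|f|+h\operatorname{Lip}_S(f)\Big). \tag{5.3}$$

### 5.1. Proof of Lemma 3.1

For a kernel $k$ and test functions $u,v$, define

$$\Lambda_k(u,v)=\iint k\,(u\oplus v)\,dP_n\,dP_n'-\int u\,dP_n-\int v\,dP_n',$$

$$\mathcal N(u,v)=h^{-d}\iint_{|z|\le2C_0}|u\oplus v|\,dP_n\,dP_n' .$$

Thus $\Lambda_k$ measures the error in the marginals of $k$, and $\Lambda_{\widehat k}=0$ by (2.2). For a positive function $b$, let

$$k_b(x,x')=\frac{b(x')e^{-D(x,x')/h^2}}{\int b\,e^{-D(x,\cdot)/h^2}\,dP_n'},\qquad T_b(x)=\int T_0\,k_b(x,\cdot)\,dP_n' .$$

Finally, put $\tau_x(y)=\{T_0(y)-T_0(x)\}k^*(x,y)$ and

$$\ell_\lambda(x)=\int\tau_x\,d\Delta'+\int\tau_xv_\lambda\,dP=\sum_{t\ge0}\frac{(-1)^t}{(1+\lambda)^t}\int K^t\tau_x\,d\Delta_t .$$

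We need three lemmas, which are proved in Sections 5.4–5.6.

**Lemma 5.1.** (i) We have $a\asymp1$ and $|k^\circ-k^*|\le Ch^\gamma g$.

(ii) For $x\in\Omega_0$, $y\in\Omega$ and $y'\in\mathbb R^d$, with the first term read as zero when $y'\notin\Omega$,

$$\big|k^*(y,y')p(y')-h^{-d}G_{x,1}\big((y'-y)/h\big)\big|\le C(h+|y-x|)^\gamma g(y,y').$$

(iii) The kernel $k^*_t$ of $K^t$ satisfies $\|k^*_t(x,\cdot)-1\|_2^2+\|k^*_t(x,\cdot)-1\|_\infty\le Ch^{-d}t^{-d/2}$.

**Lemma 5.2.** Fix $\lambda\in[\sigma^{4/3},1]$, and put $b=ae^{v_\lambda}$ and $\delta=C(h^\gamma+\sigma\lambda^{1/4})$. Then w.o.p. $b\asymp1$, $\|T_b-T_0-\ell_\lambda\|_{\Omega_0}\le h\delta$, and

$$|\Lambda_{k_b}(u,v)|\le\delta\,\mathcal N(u,v)\quad\text{for all }u,v. \tag{5.4}$$

**Lemma 5.3.** Suppose $\mathcal E$ holds, $b\asymp1$, and (5.4) holds with $h\le\delta\le h^{c_1}$ for a fixed $c_1>0$. Then $\|\widehat T-T_b\|_{\Omega_0}\le h^{1-\kappa}\delta$ for every $\kappa>0$.

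PROOF OF LEMMA 3.1. By the last two lemmas, w.o.p.,

$$\|\widehat T-T_0-\ell_\lambda\|_{\Omega_0}\le h^{1-\kappa}(h^\gamma+\sigma\lambda^{1/4}). \tag{5.5}$$

The left side is always at most $N^C$, and $\mathbb E\ell_\lambda=\mathbb EL=0$. Taking $\lambda=\sigma^{4/3}$ proves (3.2), after renaming $\kappa$.

For (3.1) we compare $\ell_\lambda$ with $L$. Let $r\in\{2,\infty\}$. Lemma 5.1(ii) and the Hölder continuity of $H$ and $p$ give

$$\|\tau_x-F_{x,0}\|_r\le Ch^\gamma h^{1-d+d/r}.$$

The function $F_{x,t+1}$ is the convolution of $F_{x,t}$ with $h^{-d}G_{x,1}(\cdot/h)$. Since $(1+|z|)g$ has a bounded integral, Lemma 5.1(ii) and Young's inequality give

$$\|KF_{x,t}-F_{x,t+1}\|_r\le C\big\|(h+|\cdot-x|)^\gamma F_{x,t}\big\|_{L^r(\mathbb R^d)}\le Ch^\gamma h^{1-d+d/r}.$$

As $K$ is a contraction on $L^r(P)$, telescoping yields $\|K^t\tau_x-F_{x,t}\|_r\le C(t+1)h^\gamma h^{1-d+d/r}$. Combining this with (2.5) and $1-(1+\lambda)^{-t}\le\min(1,\lambda t)$, we get

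$$\sum_{t\ge0}\big\|(1+\lambda)^{-t}K^t\tau_x-F_{x,t}\big\|_r\le C(\lambda^{-2}h^\gamma+\lambda^{1/4})\,h^{1-d+d/r}.$$

By (5.2), w.o.p. $\|\ell_\lambda-L\|_{\Omega_0}\le Ch\sigma(\lambda^{-2}h^\gamma+\lambda^{1/4})$. Now take $\lambda=\max(h^{4\gamma/9},\sigma^{4/3})$ and use (5.5). □

### 5.2. Proofs of Theorem 3.2, Proposition 3.3 and Theorem 3.4

PROOF OF THEOREM 3.2. The remainders are i.i.d. and Hölder in $x$ with a constant at most $N^C$. Set each one to zero off the event in (3.1), which changes its mean by a negligible power of $N$. Apply Hoeffding's inequality on a net, and note that $h\sigma/\sqrt s=(h^{2-d}\log N/N)^{1/2}$. For small $\kappa$, w.o.p.,

$$\|\bar T-T_0-\bar L\|_{\Omega_0}\le h^{1-\kappa}(h^\gamma+\sigma^{4/3})+N^{-c}(h^{2-d}/N)^{1/2}. \tag{5.6}$$

Here $\bar L=s^{-1}\sum_jL^{(j)}$ is exactly the statistic (2.4) for the full sample. By (2.5) and Bernstein's inequality, w.o.p. $\|\bar L\|_{\Omega_0}\le C(h^{2-d}\log N/N)^{1/2}$. For the last claim, $Nh^d=h^{-2\gamma}$, so that $\sigma^{4/3}\le h^\gamma\log N$. □

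PROOF OF PROPOSITION 3.3. Take a smooth $\chi$ supported in the unit ball with $|\nabla\chi(0)|=1$, and let $r=N^{-1/(d+2\gamma)}$. Keep $P$ uniform and use the potential $|x|^2/2+c_\eta r^{2+\gamma}\chi((x-x_0)/r)$. For small $c_\eta$ this pair lies in $\mathcal P$.

Its target density differs from the uniform one by at most $Cc_\eta r^\gamma$, and only on $B(x_0,r)$. The chi-square divergence is thus at most $Cc_\eta^2/N$, and the two sample laws are within $Cc_\eta$ in total variation. Under the uniform pair, the confidence set contains both values of $T_0(x_0)$ with probability at least $1-2\eta-Cc_\eta$. These values are $c_\eta r^\alpha$ apart. □

PROOF OF THEOREM 3.4. Under (3.3), the right side of (5.6) is at most $N^{-c}(h^{2-d}/N)^{1/2}$ for small $\kappa$. It remains to study $\bar L$.

By (2.5), the even and odd parts of $\sum_t\nabla G_{x,t}$ converge in $L^2(\mathbb R^d)$, uniformly over the model. In particular, their $L^2$ tails are uniformly small. Rescale by $h$, and note that the squared means of the kernels are $o(h^{2-d})$. Uniformly in $x\in\Omega_0$ and over $\mathcal P$, we obtain

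$$nh^{d-2}\operatorname{Cov}L(x)=\frac1{p(x)}\sum_{\substack{t,t'\ge1\\t+t'\text{ even}}}\int\nabla G_{x,t}\nabla G_{x,t'}^T+o(1).$$

The integral equals

$$-\nabla^2G_{x,t+t'}(0)=\frac{\sqrt{\det H(x)}\,H(x)}{(t+t')\{2\pi(t+t')\}^{d/2}} .$$

There are $2m-1$ pairs with $t+t'=2m$. Summing over $m$ gives

$$nh^{d-2}\operatorname{Cov}L(x)=\Sigma(x)+o(1). \tag{5.7}$$

Each standardized summand of $\bar L(x)$ is $O\{(Nh^d)^{-1/2}\}$, so Lindeberg's theorem applies. □

### 5.3. Proof of Theorem 3.5

We use the following case of Proposition 2.1, Corollary 4.2 and Lemma A.1 of Chernozhukov, Chetverikov and Kato (2017). Let $W_1,\dots,W_s$ be i.i.d. centered vectors in $\mathbb R^J$, with coordinate variances in $[1/2,2]$ and $\|W_j\|_\infty\le B$, where $B\ge1$. Let $\mathcal G$ be a centered Gaussian vector with the same covariance. Then:

- The Kolmogorov distance between $\|s^{-1/2}\sum_jW_j\|_\infty$ and $\|\mathcal G\|_\infty$ is at most $C\{B^2\log^7(Js)/s\}^{1/6}$.
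- With probability at least $1-1/s$, the same bound holds for the conditional law of $\|s^{-1/2}\sum_je_j(W_j-\bar W)\|_\infty$.
- An interval of length $t$ contains $\|\mathcal G\|_\infty$ with probability at most $Ct\sqrt{\log(2J)}$.

PROOF. Let $V_m(x)=\operatorname{Var}\widehat T_m^{(1)}(x)$. Under (3.3), the bound (3.1) is at most $N^{-c}(h^{2-d}/n)^{1/2}$ for small $\kappa$. Together with (5.7), (5.2) and (3.2), this gives, uniformly in $x$ and $m$,

$$V_m(x)\asymp h^{2-d}/n,\qquad|\mathbb E\widehat T_m^{(j)}(x)-T_{0,m}(x)|\le N^{-c}\{V_m(x)/s\}^{1/2},$$

$$|\widehat T_m^{(j)}(x)-\mathbb E\widehat T_m^{(j)}(x)|\le C\{V_m(x)\log N\}^{1/2}\quad\text{w.o.p.}$$

Take an $N^{-C}$-net of $\Omega_0$. Let $W_j$ collect the standardized values of $\widehat T^{(j)}_m(x)$ over $m$ and the net, set to zero when the last bound fails, and then recentered. We have $J\le N^C$ and $B=C\sqrt{\log N}$. Both Kolmogorov distances above therefore tend to zero.

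Bernstein's inequality for the squared coordinates gives $\widehat V_m(x)/V_m(x)=1+O(s^{-1/2}\log N)$ on the net, w.o.p. The block maps are $Ch^{-2}$-Lipschitz, and hence so are $\widehat V_m^{1/2}$ and $V_m^{1/2}$. Passing from the net to $\Omega_0$ thus has a negligible effect.

Let $Z=\max_m\sup_x\sqrt s\,|\bar T_m(x)-T_{0,m}(x)|/\widehat V_m(x)^{1/2}$. The two maxima built from the $W_j$ are $O_P(\sqrt{\log N})$. Consequently $Z$ and $Z^*$ differ from them by

$$O_P\big(s^{-1/2}\log^{3/2}N+N^{-c}\big)=o_P\big((\log N)^{-1/2}\big).$$

By the anti-concentration bound, both the law of $Z$ and the conditional law of $Z^*$ approach that of $\|\mathcal G\|_\infty$ in Kolmogorov distance, the latter in probability. This law is continuous, so $\mathbb P(Z\le c^*)\to1-\eta$. All bounds are uniform over $\mathcal P$. Finally, the Gaussian maximal inequality gives $c^*\le C\sqrt{\log N}$ w.o.p., which bounds the width. □

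### 5.4. Proof of Lemma 5.1

(i) Let $a_S$ be the $P$-average of $a$ on a cell $S$. The defining equation and (5.1) give $a(x)a_S\le C$ for $x\in S$, and hence $a_S\le C$. The same equation then gives $1/a\le C$, and in turn $1/a\ge c$. It also shows that $a$ is Lipschitz with a constant at most $N^C$. The bound on $k^\circ-k^*$ follows from (5.1).

(ii) Let $a_0=\{(2\pi)^{d/2}p/\sqrt{\det H}\}^{-1/2}$ and $f=\log(a/a_0)$, a bounded function. For $c_2\in(0,1)$, put

$$\vartheta(x)=h^\gamma+\{1+c_2\operatorname{dist}(x,\Omega^c)/h\}^{-1},$$

so that $\vartheta(x')\le(1+c_2|z|)\vartheta(x)$. Let $k_0$ be $k^*$ with $a_0$ in place of $a$. By (5.1), $\log\int k_0(x,\cdot)\,dP=O(\vartheta(x))$.

Integrate the derivative of $t\mapsto\log\int k_0(x,\cdot)e^{tf}dP$ over $[0,1]$. The defining equation of $a$ becomes $f=-\mathsf Mf+O(\vartheta)$. Here $\mathsf M$ is a Markov kernel whose density is at most $Cg$, and at least $ch^{-d}$ on the cell of $x$. Iterating once gives

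$$2f=(\mathsf M^2-\mathsf M)f+O(\vartheta).$$

The measures $\mathsf M^2(x,\cdot)$ and $\mathsf M(x,\cdot)$ share a mass at least $c$, and $|z|$ has a bounded mean under both. Therefore

$$\int\vartheta\,d|\mathsf M^2-\mathsf M|(x,\cdot)\le(2-2c+Cc_2)\vartheta(x).$$

For small $c_2$ we conclude that $|f|\le C\vartheta$. Thus $a=a_0\{1+O(h^\gamma)\}$ at distance at least $1/(4M)$ from $\Omega^c$.

With (5.1), this proves (ii) when $|y-x|\le1/(2M)$ and $|y'-y|\le1/(4M)$. If the first condition fails, both terms are $O(g)$. If the second fails, both are $O(hg)$.

(iii) We use the argument of Nash (1958). Norms are taken with respect to $P$, and $E_l$ denotes conditional expectation given the cells of level $l$. Since $k_2^*\ge ch^{-d}$ for $|z|\le2C_0$,

$$\|f\|_2^2-\|Kf\|_2^2=\frac12\iint k_2^*(x,x')\{f(x)-f(x')\}^2dP\,dP\ge c(2^lh)^2\|f-E_lf\|_2^2$$

for $0\le l\le l_0$. The last step compares $f$ with its cell averages and applies the lattice Poincaré inequality within each cube of level $l$.

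Take $f=k_t^*(x,\cdot)-1$ and $y_t=\|f\|_2^2\le Ch^{-d}$. We have $E_0f=0$ and $\|E_lf\|_2^2\le C2^{ld}$, because $\|f\|_1\le2$. Choose the largest $l\in\{1,\dots,l_0\}$ with $C2^{ld}\le y_t/2$, or $l=0$ if there is none. Then $2^l\ge cy_t^{1/d}$, so

$$y_t-y_{t+1}\ge ch^2y_t^{1+2/d}.$$

Hence $y_t^{-2/d}\ge ch^2t$. The sup bound follows for $t\ge2$ from the semigroup property and Cauchy–Schwarz, and is immediate for $t=1$. □

### 5.5. Proof of Lemma 5.2

*Step 1: Inequalities on cells.* Work on $\mathcal E$. Given $(u,v)$, let $\xi$ equal on each cell $S$ the $P_n$-average $\xi_S$ of $u$. Put $\mathrm{TV}(\xi)=h^d\sum_{S\sim S'}|\xi_S-\xi_{S'}|$. The quantity $\xi_S+v(x')$ is the average of $(u\oplus v)(\cdot,x')$ over $S$. Using this for $x'$ in $S$ and in adjacent cells gives

$$\int|u-\xi|\,dP_n+\int|v+\xi|\,dP_n'+\mathrm{TV}(\xi)\le C\mathcal N(u,v). \tag{5.8}$$

Cubes whose indices differ by $m\in\mathbb Z^d$ are joined by a lattice path of length $|m|_1$, and $\sum_m|m|(1+|m|)^{-d-2}<\infty$. Hence

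$$\sum_{S,S'}h^{2d}g(S,S')|\xi_S-\xi_{S'}|\le C\,\mathrm{TV}(\xi),\qquad\iint g\,|u\oplus v|\,dP_n\,dP_n'\le C\mathcal N(u,v). \tag{5.9}$$

Next, let $\nu$ be a signed measure of total mass zero. Expand $\xi$ in differences of its averages over successive dyadic levels, as in Ajtai et al. (1984). The $L^1$ lattice Poincaré inequality gives

$$\Big|\int\xi\,d\nu\Big|\le C\,\mathrm{TV}(\xi)\sum_{l=1}^{l_0}\frac{2^{-l}}h\max_{R\text{ of level }l}2^{ld}|\nu(R)|. \tag{5.10}$$

*Step 2: Stochastic bounds.* Let $\bar\sigma=\sigma\lambda^{-1/4}$, so that $\sigma\bar\sigma\le\bar\sigma^2\le\sigma\lambda^{1/4}$. Lemma 5.1(iii), (5.2) and $\sum_t(1+\lambda)^{-t}t^{-3/4}\le C\lambda^{-1/4}$ give, w.o.p.,

$$\|u_\lambda\|_\infty+\|v_\lambda\|_\infty\le C\bar\sigma .$$

In particular $b\asymp1$. Let $\mathsf k(x,\cdot)$ be either $k^*(x,\cdot)$ or a coordinate of $\tau_x/h$. We claim that w.o.p., for all $x,S,S'$,

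$$\Big|\int_S\mathsf k(x,\cdot)\,d\Delta'\Big|\le C\sigma h^dg(x,S),\qquad\Big|\int_S\mathsf k(x,\cdot)v_\lambda\,d\Delta'\Big|\le C\sigma\bar\sigma h^dg(x,S), \tag{5.11}$$

$$\Big|\iint_{S\times S'}k^*\,d\Delta\,d\Delta'\Big|\le C\sigma^2h^{2d}g(S,S'). \tag{5.12}$$

The same bounds hold with the two samples interchanged.

The first bound is (5.2), and it implies $\|K\Delta\|_\infty+\|K\Delta'\|_\infty\le C\sigma$. The bound (5.12) follows from it by applying (5.2) conditionally on the first sample. For the second bound in (5.11), write $(1+\lambda)v_\lambda=-K\Delta-Ku_\lambda$. The term $K\Delta$ is again handled by conditioning on the first sample. For the term $Ku_\lambda$, use

$$\Big|\int_S\mathsf k(x,\cdot)k^*(\cdot,y)\,d\Delta'\Big|\le C\sigma h^dg(x,S)g(S,y)$$

uniformly in $(x,y)$, and integrate against $u_\lambda(y)P(dy)$.

Now let $\nu=\lambda(u_\lambda-v_\lambda)P$, which has total mass zero. For a cell $R$ of level $l$, the quantity $\nu(R)$ is a sum of integrals against $\Delta$ and $\Delta'$. The integrands are bounded by $C$ in sup norm and by $C2^{-ld/2}$ in $L^2$, because $K$ is a contraction and $\lambda\sum_{t\ge1}(1+\lambda)^{-t}=1$. Together with the sup bound on $u_\lambda$ and $v_\lambda$, this gives w.o.p.

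$$2^{ld}|\nu(R)|\le C\sigma\min\{\lambda^{3/4},(2^lh)^{3/2}\}.$$

The sum in (5.10) is therefore at most $C\sigma\lambda^{1/4}$.

*Step 3: The marginal error.* Let $w=u_\lambda\oplus v_\lambda$ and $k^\dagger=k^*(1+w)$. By (2.3),

$$\int k^\dagger(x,\cdot)\,dP_n'-1=-\lambda u_\lambda(x)+\int(k^*w)(x,\cdot)\,d\Delta' .$$

By (5.11) this is $O(\sigma\lambda^{1/4})$, and the same holds for the columns. By (5.8), it thus suffices to bound $\Lambda_{k^\dagger}(\xi,-\xi)$.

Write $\partial\xi(x,x')=\xi(x)-\xi(x')$. Double stochasticity of $k^*$ and (2.3) give, respectively,

$$\Lambda_{k^*}(\xi,-\xi)=\iint k^*\partial\xi\,d\Delta\,d\Delta'+\int\xi(K\Delta'-K\Delta)\,dP,$$

$$\iint k^*w\,\partial\xi\,dP\,dP=-\int\xi(K\Delta'-K\Delta)\,dP-\int\xi\,d\nu .$$

The first-order terms cancel, and we obtain

$$\Lambda_{k^\dagger}(\xi,-\xi)=\iint k^*\partial\xi\,d\Delta\,d\Delta'+\iint k^*w\,\partial\xi\,d(P_n\otimes\Delta'+\Delta\otimes P)-\int\xi\,d\nu .$$

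By (5.11) and (5.12), each $S\times S'$ contributes at most $C\sigma\bar\sigma h^{2d}g(S,S')|\xi_S-\xi_{S'}|$ to the double integrals. Hence (5.8)–(5.10) give $|\Lambda_{k^\dagger}|\le C\sigma\lambda^{1/4}\mathcal N$.

Finally, $|k^\circ e^w-k^\dagger|\le C(h^\gamma+\bar\sigma^2)g$. So the rows of $k^\circ e^w$ have mass $1+O(h^\gamma+\sigma\lambda^{1/4})$, and normalizing them produces $k_b$. Thus $|k_b-k^\dagger|\le C(h^\gamma+\sigma\lambda^{1/4})g$, and (5.9) proves (5.4).

*Step 4: The map.* For $x\in\Omega_0$,

$$T_b(x)-T_0(x)=\frac{\int\{T_0-T_0(x)\}k^\circ(x,\cdot)e^{v_\lambda}\,dP_n'}{\int k^\circ(x,\cdot)e^{v_\lambda}\,dP_n'} .$$

The denominator is $1+O(h^\gamma+\bar\sigma)$. The numerator is

$$\int\tau_x\,dP+\ell_\lambda(x)+\int\tau_xv_\lambda\,d\Delta'+O\{h(h^\gamma+\bar\sigma^2)\}.$$

The first term is $O(h^{1+\gamma})$, by Lemma 5.1(ii) and the symmetry of the Gaussian density. By (5.11), the second is $O(h\bar\sigma)$ and the third is $O(h\sigma\bar\sigma)$. The claim follows. □

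### 5.6. Proof of Lemma 5.3: Controlling the Sup Norm

This proof is deterministic. Write $k=k_b$ and $\widehat k=ke^\omega$, with $\omega=\widehat u\oplus\widehat v$ and $\widehat u(x)=-\log\int k(x,\cdot)e^{\widehat v}dP_n'$. Put $U=h\widehat u$. Differentiation gives

$$h\nabla U=T_b-\widehat T,\qquad h^3\nabla^2U(x)=\operatorname{Cov}_{k(x,\cdot)P_n'}(T_0)-\operatorname{Cov}_{\widehat k(x,\cdot)P_n'}(T_0). \tag{5.13}$$

Using (2.2) and shifting by a constant, we may assume that $|\widehat u|,|\widehat v|\le Ch^{-2}$. By (5.4),

$$\Big|\iint(\widehat k-k)(u\oplus v)\,dP_n\,dP_n'\Big|\le\delta\,\mathcal N(u,v)\quad\text{for all }u,v. \tag{5.14}$$

Define the row energy $e(x)=\int k(x,\cdot)\,\omega(e^\omega-1)\,dP_n'$. Then $\int k|\omega|\,dP_n'\le C(\sqrt e+e)$. Taking $(u,v)=(\widehat u,\widehat v)$ in (5.14) gives

$$\int e\,dP_n\le C\delta^2. \tag{5.15}$$

We also have

$$\int|\widehat k-k|(x,\cdot)(1+|z|)\,dP_n'\le C\sqrt{e(x)}. \tag{5.16}$$

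To see this, apply Cauchy–Schwarz and bound $\int k(1+|z|)^2(e^\omega-1)/\omega\,dP_n'$. Where $\omega>1+|z|^2/(4M)$, the integrand is at most $C\widehat k$. Elsewhere it is at most $Cg$.

*Step 1: From energy to gradients.* Let $e^*(x)=h^{-d}\int_{B(x,C_1h)}e\,dP_n$ for a large constant $C_1$. We show that, if $B(x,C_1h)\subset\Omega$,

$$|\nabla U(x)|^2\le Ce^*(x),\qquad\text{and}\qquad h^2|\nabla^2U(x)|^2\le Ce^*(x)\ \text{ when }e^*(x)\le c_0. \tag{5.17}$$

Let $C_2=2M(1+C_0M)$ and $C_1=C_2+C_0$. In each cell $S$ meeting the closed ball of radius $C_2h$ about $x$, choose a sample point $x_S$ with $e(x_S)\le Ce^*(x)$. Then

$$e^{-C(1+|z|)}\max_Sk(x_S,x')\le k(x,x')\le Ce^{-|z|}\sum_Sk(x_S,x'). \tag{5.18}$$

The lower bound follows from $\nabla_xD=T_0(x)-T_0(x')$. The upper bound is clear when $|z|\le C_2$. Otherwise, move from $x$ a distance $C_2h$ toward $x'$. By convexity of $D(\cdot,x')$ and (5.1), this lowers $D/h^2$ by at least $C_2|z|/(2M)$. Moving on to the chosen point of the cell reached raises it by at most $C_0M(|z|+C_0)$. This proves (5.18).

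Suppose $e^*(x)\le c_0$, and let $V$ be the $P_n'$-average of $e^{\widehat v}$ on the cell of $x$. On that cell $k(x_S,\cdot)\ge ch^{-d}$, so (5.16) gives $|e^{\widehat u(x_S)}V-1|\le C\sqrt{e^*(x)}\le1/2$ for every $S$. Therefore

$$|e^{\widehat v}/V-1|\le2|e^{\omega(x_S,\cdot)}-1|+C\sqrt{e^*(x)} .$$

By (5.18) and (5.16), $\int k(x,\cdot)|e^{\widehat v}/V-1|(1+|z|)^2dP_n'\le C\sqrt{e^*(x)}$. For small $c_0$, normalizing gives the same bound for $\int|\widehat k-k|(x,\cdot)(1+|z|)^2dP_n'$. Both parts of (5.17) now follow from (5.13).

Suppose instead that $e^*(x)>c_0$. By (5.18), Jensen's inequality and (5.16),

$$e^{\widehat u(x_S)-\widehat u(x)}=\int\frac{k(x,\cdot)}{k(x_S,\cdot)}\widehat k(x_S,\cdot)\,dP_n'\ge e^{-C\sqrt{e^*(x)}} .$$

The upper bound in (5.18) then gives $\int e^{|z|}\widehat k(x,\cdot)\,dP_n'\le e^{C\sqrt{e^*(x)}}$. A second use of Jensen's inequality yields $|\widehat T(x)-T_0(x)|\le Ch\sqrt{e^*(x)}$. Since $|T_b-T_0|\le Ch$, this proves (5.17).

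For the remaining steps, fix $x_0\in\Omega_0$ and $0<\kappa<\min(c_1,1)$. Write $B_r=B(x_0,r)$ and $E(r)=r^{-d}\int_{B_r}e\,dP_n$. We show that there is a constant $C_*\ge1$ with the following property. For every $\theta\le1/100$ there are $r_\theta\le1/(2M)$ and $C_\theta$ such that, for large $N$,

$$h^{1-\kappa}\le r\le r_\theta,\quad E(r)\le h^{c_1}\quad\Longrightarrow\quad E(\theta r)\le C_*E(r)+C_\theta\delta^2. \tag{5.19}$$

In Steps 2–4, $C$ does not depend on $\theta$, and $o(1)$ refers to $N\to\infty$ with $\theta$ fixed.

*Step 2: Long pairs are negligible.* Let $\rho=r(h/r)^{1/(d+2)}$, so that $\rho/r=o(1)$ and $\rho/h\ge h^{-\kappa/2}$. By (5.17),

$$\int_{B_{r/2}}|\nabla U|^2\le Cr^dE(r),\qquad\int_{B_{r/2}}|\widehat T-T_0|^2\le Ch^2r^d .$$

Suppose $\widehat T(x)-T_0(x)$ has length above $\rho$ and unit direction $\mathbf e$ at some $x\in B_{r/4}$. Let $t=\rho/(8M)$. For $y\in B(x+t\mathbf e,t/4)$, monotonicity of $\widehat T$ gives

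$$\langle\widehat T(y)-T_0(y),y-x\rangle\ge\tfrac34\rho t-M|y-x|^2\ge\tfrac12\rho t .$$

This forces $\rho^{d+2}\le Ch^2r^d$, which is false. Hence $|\widehat T-T_0|\le\rho$ on $B_{r/4}$.

For a sample point $x'$, the function $y\mapsto h^2\log\widehat k(y,x')$ is concave and at most $h^2\log n$. Its gradient is $T_0(x')-\widehat T(y)$. Along the segment from $x'$ to $x$, its slope is therefore at most $-\rho$ at every point of $B_{r/4}$ that lies at distance at least $2M\rho$ from $x'$. By concavity, it stays so beyond such a point.

Call $(x,x')$ *long* if $|x-x'|>(2M+1)\rho$. For a long pair with an endpoint in $B_{r/8}$, we conclude that $\widehat k(x,x')\le ne^{-\rho^2/h^2}$. Both $k$ and $\widehat k$ are thus smaller than any power of $N$ on such pairs. Their contributions below are absorbed into the terms involving $\delta$.

*Step 3: A Caccioppoli inequality.* Let $R=\theta r$, and let $\bar U$ be the mean of $U$ on $B_{4R}$. Take a $1/R$-Lipschitz function $\chi$ with values in $[0,1]$, equal to one on $B_R$ and zero outside $B_{2R}$. Use $u=\chi^2(\widehat u-\bar U/h)$ and $v=\chi^2(\widehat v+\bar U/h)$ in (5.14). Then

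$$u\oplus v=\chi^2(x')\,\omega+h^{-1}\{\chi^2(x)-\chi^2(x')\}\{U(x)-\bar U\}.$$

Put $I=\int\chi^2e\,dP_n$ and $I'=R^{-2}\int_{B_{3R}}|U-\bar U|^2dP_n$. On pairs that are not long,

$$|\chi^2(x)-\chi^2(x')|\le C\min\Big\{\frac\rho R,\ \frac{h|z|}R\Big(\chi(x)+\frac\rho R\Big)\Big\}\mathbf 1_{B_{3R}}(x).$$

The first term of $u\oplus v$ therefore contributes at least $I-o(1)r^dE(r)$ to the integral in (5.14). By (5.16) and Young's inequality, the second contributes at most $I/4+CI'+o(1)r^dE(r)$ in absolute value. Using $\int k|\omega|\,dP_n'\le C(\sqrt e+e)$, we also get

$$\delta\mathcal N(u,v)\le I/4+CI'+C\delta^2R^d+o(1)r^dE(r).$$

By (5.17), the oscillation of $U$ on a cell is at most $Ch\sup\sqrt{e^*}$, with the supremum over a ball of radius $C_0h$ containing the cell. So $P_n$ may be replaced by Lebesgue measure in $I'$, at the cost of a constant factor, a slightly larger ball, and an error $o(1)r^dE(r)$. Altogether,

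$$E(\theta r)\le CR^{-d-2}\int_{B_{4R}}|U-\bar U|^2\,dx+C\delta^2+o(1)E(r). \tag{5.20}$$

*Step 4: Harmonic approximation.* Let $H_0=H(x_0)$. Take $\xi\in C_c^\infty(B_{r/16})$ with $\|\nabla\xi\|_\infty+r\|\nabla^2\xi\|_\infty\le1$. Use $(u,v)=(-\xi,\xi)$ in (5.14), for which $\mathcal N\le Chr^d$. On pairs that are not long,

$$\xi(x')-\xi(x)=\big\langle H_0^{-1}\nabla\xi(x),\,T_0(x')-T_0(x)\big\rangle+O\big\{h|z|(r^\gamma+\rho/r)\big\}\mathbf 1_{B_{r/8}}(x).$$

By (5.13) and (5.16),

$$\Big|\int\langle H_0^{-1}\nabla\xi,\nabla U\rangle\,dP_n\Big|\le Cr^d\big\{\delta+(r^\gamma+\rho/r)\sqrt{E(r)}\big\}.$$

We next replace $P_n$ by $P$. Let $e_S^*$ be the supremum of $e^*$ on a ball of radius $C_0h$ containing $S$. If $e_S^*\le c_0$, then (5.17) and (5.3) bound the error on $S$ by $Ch^d\sqrt{e_S^*}/\log N$. Otherwise the error is at most $Ch^d\sqrt{e_S^*}\le Ch^de_S^*$. Sum over cells, and then replace $p$ by $p(x_0)$. We obtain

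$$r^{-d}\Big|\int\langle H_0^{-1}\nabla\xi,\nabla U\rangle\,dx\Big|\le C\delta+C\{r^\gamma+o(1)\}\sqrt{E(r)}. \tag{5.21}$$

For each $\theta$ there is $\eta_\theta\in(0,1)$ with the following property. Suppose $W$ satisfies $\int_{B(0,1/16)}|\nabla W|^2\le1$ and $|\int\langle H_0^{-1}\nabla\xi,\nabla W\rangle|\le\eta_\theta$ for all test functions on that ball with $\|\nabla\xi\|_\infty+\|\nabla^2\xi\|_\infty\le1$. Then

$$\inf_{t\in\mathbb R}\ \theta^{-d-2}\int_{B(0,4\theta)}|W-t|^2\le C ,$$

with $C$ depending only on $d$ and $M$. Otherwise, by Rellich's theorem, a sequence of counterexamples with mean zero would converge in $L^2$ along a subsequence. The limit would solve a constant-coefficient elliptic equation and have energy at most one. Its gradient on $B(0,1/25)$ would be bounded in terms of $d$ and $M$, which is a contradiction for large $C$.

Apply this to $W(y)=U(x_0+ry)/(r\mu)$, with $\mu=C\{\sqrt{E(r)}+\delta/\eta_\theta\}$. The hypotheses hold by Step 2 and (5.21), once $r_\theta$ is small and $N$ is large. The first term in (5.20) is then at most $C\mu^2$. This proves (5.19).

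*Step 5: Iteration.* Choose $\theta$ with $2C_*\le\theta^{-\kappa}$. By (5.15), $E(r_\theta)\le C\delta^2$. Induction with (5.19) gives

$$E(\theta^mr_\theta)\le C(2C_*)^m\delta^2\le Ch^{-\kappa}\delta^2,$$

down to the first radius below $h^{1-\kappa}$. The hypothesis $E\le h^{c_1}$ is preserved because $\kappa<c_1$. At the final radius we obtain $e^*(x_0)\le Ch^{-(d+1)\kappa}\delta^2$. By (5.17) and (5.13),

$$|\widehat T(x_0)-T_b(x_0)|\le Ch^{1-(d+1)\kappa/2}\delta .$$

The constants do not depend on $x_0$, and $\kappa$ is arbitrarily small. □
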